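\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\newtheorem{Que}[equation]{Question}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{Rigidity of isometric horospheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the induced Riemannian metric on one horosphere determines the universal cover of a closed, negatively curved manifold of dimension at least three. Unless both manifolds have constant curvature, every isometry between two horospheres extends to an isometry of the universal covers. No pinching is assumed. This answers a question of Besson, Courtois and Hersonsky. The main step is to show that the horospheres of a manifold which is not locally symmetric satisfy no nontrivial smooth differential equation.
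\end{abstract}

\maketitle

\section{Introduction}

Many rigidity theorems in negative curvature recover a metric from data attached to the boundary at infinity. Each boundary point carries a natural Riemannian manifold, a horosphere, and one would like to know how much this manifold remembers. Besson, Courtois and Hersonsky asked the following.

\begin{Que}[\cite{BCH}, Question 1.1]\label{question}
Can the geometry of a closed, negatively curved manifold of dimension at least three be recovered from the geometry of its horospheres?
\end{Que}

The known answers compare the manifold with a symmetric space. By the work of Foulon--Labourie \cite{FL}, Benoist--Foulon--Labourie \cite{BFL} and Besson--Courtois--Gallot \cite{BCG}, horospheres of constant mean curvature occur only in the locally symmetric case. Mean curvature is extrinsic, and Question~\ref{question} is aimed at the \emph{intrinsic} metric. In \cite{BCH}, real hyperbolic manifolds are characterized among suitably pinched ones by the equality of parallel transport and stable holonomy on one horosphere. In \cite{BCH2}, they are characterized without pinching by the existence of one horosphere of nonnegative scalar curvature. In this paper we answer Question~\ref{question} for an arbitrary pair of metrics.

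\smallskip

A related line of work starts from Ratner's rigidity of horocycle flows \cite{Ra}. Marcus \cite{Mar}, Abe \cite{Abe}, Burniol Clotet \cite{Bur} and Gogolev \cite{Go} show, in increasing generality, that a homeomorphism matching the horospherical foliations yields a conjugacy of the flows, up to a constant change of time. To pass from there to an isometry one needs marked length spectrum rigidity, which is open in higher dimensions. Accordingly, the isometries obtained in \cite{Go} concern locally symmetric metrics and pairs of nearby metrics. Here no map between the closed manifolds is given, and we do not go through the length spectrum.

\smallskip

Let us fix the notation. Throughout, $(M,g)$ is a closed, connected, $C^\infty$ Riemannian manifold of dimension $n+1\geq3$ and of negative sectional curvature. Its universal cover is $\tilde M$ and its fundamental group is $\Gamma$. The Busemann function of $\xi\in\partial\tilde M$, normalized at a base point, is denoted by $B_\xi$. Its level sets are the horospheres centred at $\xi$, and they always carry the induced Riemannian metric. A vector $v\in T^1\tilde M$ is identified with the pair $(x,\xi)$ formed by its foot point and its forward endpoint, and $H_v$ is the horosphere through $x$ centred at $\xi$. Primes refer to a second manifold $(M',g')$ of the same kind.

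\begin{Thm}[Main Theorem]\label{main}
Let $M$ and $M'$ be closed, negatively curved manifolds of dimension at least three, and let $f:H\to H'$ be an isometry from one horosphere of $\tilde M$ onto one horosphere of $\tilde M'$. Then either both manifolds have constant curvature, or $f$ extends to an isometry $\tilde M\to\tilde M'$. If $M$ is not locally symmetric, then $M$ and $M'$ have a common finite Riemannian cover.
\end{Thm}

Both restrictions are necessary. Horospheres are Euclidean for every value of a constant negative curvature, and all horocycles of all surfaces are isometric to a line.

\smallskip

The proof rests on a second theorem. For $k\geq2$, let $J^k\to T^1M$ be the bundle whose fibre over $v$ consists of the $k$-jets of hypersurfaces normal to $v$. In normal coordinates, this fibre is a vector space of Taylor polynomials. The jets of the horospheres form a H\"older section $j^k$ of $J^k$.

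\begin{Thm}\label{free}
Assume that $M$ is not locally symmetric. Let $\Phi$ be a smooth function defined near a point $j^k(v_0)$ of $J^k$. If $\Phi(j^k(v))=0$ for all $v$ near $v_0$, then all the derivatives of $\Phi$ vanish at $j^k(v_0)$.
\end{Thm}

Thus constant mean curvature may be replaced, in the result quoted above, by any nontrivial differential equation of any order. Here are three examples.

\begin{Cor}\label{examples}
Each of the following conditions implies that $M$ is locally symmetric.
\begin{enumerate}
\item One horosphere has constant scalar curvature.
\item The principal curvatures of one horosphere satisfy a nontrivial polynomial relation.
\item The scalar curvature of the horospheres is a $C^\infty$ function on some nonempty open subset of $T^1M$.
\end{enumerate}
\end{Cor}

Besides standard material, we use the following four results.

\begin{Thm}\label{quoted}
\begin{enumerate}
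\item \textup{(\cite{BFL}, \cite{BCG})} If the stable and unstable distributions of the geodesic flow of $M$ are $C^\infty$, then $M$ is locally symmetric.
\item \textup{(\cite{But}, Theorem 1.1)} If, for each periodic orbit, all the eigenvalues of the return map on the stable space have the same modulus, then $M$ has constant curvature.
\item \textup{(\cite{Fo})} A $C^0$ foliation of a sphere which is invariant under a homeomorphism with north-south dynamics has dimension or codimension zero.
\item \textup{(\cite{Ga})} Let $\mathcal D$ be a filtered $\mathbb Q$-algebra with $\gr\mathcal D$ commutative and Noetherian, and let $\mathcal J$ be a left ideal. Then the radical of $\gr\mathcal J$ is closed under the Poisson bracket.
\end{enumerate}
\end{Thm}

Let us describe the proof. A differential equation satisfied by the horospheres produces a smooth geometric structure on a dense open set, invariant under the geodesic flow. All such structures are governed by Zimmer's algebraic hull \cite{Fe}, which plays here the role of Malgrange's Galois groupoid \cite{Mal}. The hull gives a transitive Lie algebra of formal symplectic vector fields. We study it through its characteristic variety, following an idea of Guillemin, Quillen and Sternberg \cite{GQS}. If it is not the full symplectic algebra, then the flow preserves a tensor, a connection or a special isotropic foliation. We rule these out, outside the symmetric case, by global arguments. The main difficulty is that they are only defined on a dense open set, and it is overcome by two extension results.

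\smallskip

For the Main Theorem, Theorem~\ref{free} first shows that curvature invariants give local coordinates on horospheres. A drift argument in the spirit of \cite{Ra,Mar} then extends $f$ to a family of maps $\psi_\xi:\tilde M\to\tilde M'$ which are isometric on each horosphere centred at $\xi$. These maps could still slide the horospheres along themselves, or change their spacing. We show that either defect would impose a differential equation on horospheres, against Theorem~\ref{free}.

\smallskip

Section~\ref{horo} collects facts on horospheres and on H\"older maps. Section~\ref{extension} contains the extension results. Theorem~\ref{free} is proved in Section~\ref{hull}, and Theorem~\ref{main} in Section~\ref{isometry}.

\section{Geometry of horospheres and H\"older families}\label{horo}

\subsection{Horospheres and the geodesic flow}
Let the curvature lie in $[-b^2,-a^2]$ with $a>0$. We write $\phi_t$ for the geodesic flow, $X$ for its generator, $\alpha$ for the contact form and $\omega=d\alpha$. Then $\ker\alpha=E^s\oplus E^u$, where $E^s$ and $E^u$ are H\"older, Lagrangian, and tangent to the strong foliations $W^{ss}$ and $W^{su}$. We use the Sasaki metric on $T^1M$. Distances inside strong leaves are measured on the corresponding horospheres. The following facts are classical, see \cite{An}, \cite{HI} and \cite[Section 2]{BCH}.

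\begin{enumerate}
\item[(H1)] Periodic orbits are dense in $T^1M$, and so is every strong leaf. Hence, given a nonempty open set, there is $D$ such that it meets every ball of radius $D$ in every strong leaf.
\item[(H2)] The functions $B_\xi$ are smooth, with derivatives bounded uniformly in $\xi$. Since $\nabla B_\xi$ is H\"older in $\xi$, interpolation shows that all the jets of $B_\xi$ are locally H\"older in $\xi$.
\item[(H3)] The second fundamental form $U=\Hess B_\xi|_{TH}$ has eigenvalues in $[a,b]$. Flowing towards $\xi$ for a time $t>0$ multiplies horospherical distances by factors in $[e^{-bt},e^{-at}]$. Horospherical distances are bounded in terms of distances in $\tilde M$.
\item[(H4)] For $\eta\neq\xi$, put $(\eta|\xi)=-\frac12(B_\eta(y)+B_\xi(y))$, where $y$ is any point of the geodesic $(\eta,\xi)$. This function is continuous and tends to $+\infty$ at the diagonal. The angle between $\eta$ and $\xi$ seen from $x$ tends to zero if and only if $B_\eta(x)+B_\xi(x)+2(\eta|\xi)$ tends to $+\infty$.
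\end{enumerate}

The space of oriented geodesics $\cG=T^1\tilde M/\R$ is a symplectic manifold of dimension $2n$. It retracts onto each Lagrangian sphere $T^1_x\tilde M$, so it is simply connected. Along this sphere, the projection to $\tilde M$ identifies both $E^s$ and $E^u$ with $TS^n$, and $\omega$ pairs them by the definite form $\pm(U(v)+U(-v))$. The flip $\sigma(v)=-v$ commutes with $\Gamma$, reverses $\omega$, and exchanges $E^s$ and $E^u$. We identify $\Gamma$-invariant objects on $\cG$ with flow-invariant objects on $T^1M$, and $T\cG$ with $\ker\alpha$.

\subsection{Free maps}
A smooth function is \emph{flat} at a point if its Taylor series there is zero.

\begin{Def}
A locally H\"older map $u$ from a manifold to $\R^m$ is \emph{free} if every locally defined smooth function $\Phi(v,y)$ which vanishes on the graph of $u$ is flat along this graph.
\end{Def}

This notion is invariant under smooth changes of coordinates in the fibres, so it applies to sections of bundles. Theorem~\ref{free} says that $j^k$ is free.

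\begin{Lem}\label{holder}
Let $u$ be locally H\"older.
\begin{enumerate}
\item Assume that $\partial_y\Phi$ vanishes on the graph whenever $\Phi$ does. Then $u$ is free. In general, every nonempty open set contains another one on which $u=\varphi(v,u')$, with $\varphi$ smooth and $u'$ free.
\item Let $u=(y,w)$ be free, and let $\Phi$ be smooth with $\partial_w\Phi=0$ on the graph. Then locally $\Phi(v,y(v),w(v))=\Psi(v,y(v))$ for a smooth function $\Psi$.
\item If $u$ and $y=\varphi(v,u)$ are both free, with $\varphi$ smooth, then $\partial_u\varphi(v,u(v))$ is onto for $v$ in a dense open set.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) By induction, all the $y$-derivatives of $\Phi$ vanish on the graph. Taylor's formula in $y$ gives $\Phi(v,u(v_0))=O(|u(v)-u(v_0)|^N)$ for every $N$. As $u$ is H\"older, $\Phi(\cdot,u(v_0))$ is flat at $v_0$. The same holds for the $y$-derivatives of $\Phi$, so $\Phi$ is flat. For the second assertion, choose an open subset and a family $u'$ of components of $u$ such that $u=\varphi(v,u')$, with as few components as possible. By the implicit function theorem, $u'$ satisfies the hypothesis of the first assertion.

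(2) By freeness, $\partial_w\Phi$ is flat along the graph. Hence replacing $w(v)$ by $w(v_0)$ changes each derivative $\partial^\kappa_{v,y}\Phi(v,y(v),w(v))$ by $O(|v-v_0|^N)$, for every $N$. These derivatives therefore form a Whitney jet on the graph of $y$, and Whitney's extension theorem gives $\Psi$.

(3) Otherwise, $\partial_u\varphi(v,u(v))$ has constant rank $r<\dim y$ on some open set. Change the coordinates $u$ into $(y',w)$, where $y'$ consists of $r$ components of $y$. Any other component of $y$ has zero $w$-derivative on the graph. By (2) it is a smooth function of $(v,y')$, so $y$ is not free.
\end{proof}

\section{Invariant structures on dense open sets}\label{extension}

In this section, $O\subset T^1M$ is a dense, open, flow-invariant set, and $\cK\subset O$ is a compact set with nonempty interior. If the forward orbit of $v$ returns to a compact subset of $O$ at arbitrarily large times, then the whole weak stable leaf of $v$ lies in $O$. In particular, both weak leaves of a periodic point of $O$ lie in $O$.

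\subsection{Extension of invariant sections}

\begin{Lem}\label{bounded}
Let $W\subset T^1M$ be open. A smooth function on $O\cap W$, each of whose derivatives is bounded, extends smoothly to $W$.
\end{Lem}

\begin{proof}
Two nearby periodic points $v,w\in O$ are joined by a path of length at most $Cd(v,w)$ contained in the stable leaf of $v$ and the weak unstable leaf of $w$. This path lies in $O$. By Taylor's formula along such paths, the derivatives of the function at the periodic points satisfy Whitney's conditions, locally uniformly in $W$. These points are dense.
\end{proof}

\begin{Pro}\label{tensor}
Let the geodesic flow lift to a smooth linear flow on a vector bundle over $T^1M$. Then every smooth invariant section over $O$ extends smoothly to $T^1M$.
\end{Pro}

\begin{proof}
It suffices to prove that every such section $s$ is bounded. Indeed, this then applies to the jets of $s$, which are invariant sections of the jet bundles, and Lemma~\ref{bounded} concludes.

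Fix a periodic orbit in $O$. The union of the closed unit strong stable balls centred on it is a forward invariant compact subset of $O$. Let $m_j<\infty$ be the supremum on this set of the $j$-th covariant derivative of $s$ along strong stable leaves. None of the constants below depends on the orbit.

The linear flow $G_t$ has norm at most $Ce^{A|t|}$. Differentiating $s=G_{-T}\circ s\circ\phi_T$ gives an inequality of Lasota--Yorke type,
\[
m_r\leq C_re^{(A-ra)T}m_r+C_{r,T}\sum_{j<r}m_j .
\]
Choose $r>A/a$ and then $T$ large. We obtain $m_r\leq C'\sum_{j<r}m_j$.

Let $\delta>0$. By (H1) and (H3), for $t$ large the compact set $\phi_t\cK\subset O$ meets every strong stable ball of radius $\delta/2$. It is thus $\delta$-dense in each unit ball. The derivatives of $s$ are bounded on it, so $m_j\leq C_\delta+\delta m_{j+1}$ for $j<r$. Therefore
\[
\sum_{j<r}m_j\leq rC_\delta+\delta(1+C')\sum_{j<r}m_j .
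\]
With $\delta$ small, this bounds $m_0$. Periodic orbits are dense, so $s$ is bounded.
\end{proof}

\subsection{Null distributions}
Proposition~\ref{tensor} does not apply to invariant subbundles. We only need to deal with one kind of them.

\begin{Def}
A \emph{null distribution} is a smooth invariant subbundle $F\subset\ker\alpha$ over some set $O$, which is isotropic for $\omega$ and whose orthogonal $F^\perp$ is integrable on $\cG$.
\end{Def}

Let $F$ be null. We take $O$ to be the largest open set to which $F$ extends smoothly. At periodic points, hence everywhere on $O$ by continuity, $F$ is preserved by the projection onto $E^s$. So $F=F^s\oplus F^u$, with locally H\"older subbundles $F^s\subset E^s$ and $F^u\subset E^u$. Their ranks are constant, since the flow is transitive.

\begin{Pro}\label{null}
For every null distribution, $F^s=0$ or $F^u=0$. In particular, a null distribution which is invariant under the flip is zero.
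\end{Pro}

Locally, $F^\perp$ is defined by Poisson commuting functions on $\cG$. Their Hamiltonian fields, lifted to $\ker\alpha$, form a frame $Y_1,\dots,Y_m$ of $F$. These fields commute with each other and with $X$, and they preserve $\omega$. Declaring them parallel gives the leaves of $F$ a flow-invariant affine structure, which does not depend on the choices. Let
\[
\Theta(v,\theta)=\exp_v(\theta),\qquad \Theta_s(v,\theta)=\exp_v(s\theta)
\]
be its exponential map. It is defined on an open subset of the total space of $F$.

Let $\theta\in F^s(v)$. If the forward orbit of $v$ returns to a compact subset of $O$ at arbitrarily large times, the identity $\phi_t\circ\Theta=\Theta\circ D\phi_t$ shows that $\Theta(v,\theta)$ is defined and lies in $W^{ss}(v)$. By continuity, for every $v\in O$ the curve $\Theta_s(v,\theta)$ stays in $W^{ss}(v)$ as long as it is defined. Thus $F^s$, and likewise $F^u$, is tangent to affine subspaces of the leaves of $F$. The next two lemmas show that all these subspaces are complete.

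\begin{Lem}\label{jets}
For every $k$, the $k$-jet of $\Theta$, restricted to the points of $F^s$ at which $\Theta$ is defined, extends continuously to the total space of $F^s$.
\end{Lem}

\begin{proof}
The idea is that, after flowing for a short time, $\Theta_s$ is almost polynomial in $s$. It is then controlled by its values for small $s$.

Fix a compact set $\Sigma\subset F^s$, and $s_0\in(0,1]$ such that $\Theta_s$ is defined near $\Sigma$ for $0\leq s\leq s_0$. Choose $\Lambda$ with $\|D^i\phi_t\|\leq C_ie^{i\Lambda|t|}$ for all $i\geq1$. For $z=(v,\theta)\in\Sigma$, let $c_t(s)=\phi_t\Theta_s(z)$, and let $J_t(s)$ be the $k$-jet of $\phi_t\circ\Theta_s$ at $z$. We read both in normal coordinates of $T^1M$ centred at $\phi_tv$. Call $z$ \emph{$T$-good} if $\phi_{t_0}v\in\cK$ for some $t_0\in[T,2T]$. Fix $\epsilon\in(0,1)$. Below, $T$ is large, and constants may depend on $k$, $\Sigma$ and $\epsilon$, but not on $T$ or $z$.

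\smallskip\noindent\emph{Step 1.} We claim that if $z$ is $T$-good, then for $t=\epsilon T$ we have
\begin{equation}\label{long}
|\partial_s^jc_t|\leq C_je^{-(j+1)\delta T},\qquad |\partial_s^jJ_t|\leq C_je^{(A-j\delta)T}\qquad(j\geq0,\ 0\leq s\leq e^{\delta T}),
\end{equation}
with $A,\delta>0$ independent of $j$.

First, (\ref{long}) holds for $t=t_0$ with $\delta=a/2$. Indeed $\phi_{t_0}\circ\Theta_s=\Theta_s\circ D\phi_{t_0}$, we have $|D\phi_{t_0}\theta|\leq Ce^{-aT}$, and $\Theta$ is smooth near the zero section over $\cK$. The at most $k$ derivatives in $z$ cost a factor $e^{AT}$.

Assume now (\ref{long}) for some $t\in[\epsilon T,2T]$, and fix an integer $N\geq4a/\delta$. On $[0,s_0]$ we have $|c_t|\leq Ce^{-at}$, because $\Theta_s(z)$ lies in a bounded part of $W^{ss}(v)$. On this interval, $c_t$ differs from its Taylor polynomial of degree $N-1$ by at most $Ce^{-N\delta T}\leq Ce^{-at}$. So the coefficients of this polynomial are $O(e^{-at})$. Put $\delta'=\min(\delta/2,a\epsilon/2N)$. Using Taylor's formula for $j<N$, and (\ref{long}) for $j\geq N$, we get
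\[
|\partial_s^jc_t|\leq C_je^{-at/2}e^{-j\delta'T}\qquad(j\geq0,\ 0\leq s\leq e^{\delta'T}).
\]
Compose with $\phi_{-\tau}$, where $0\leq\tau\leq at/4\Lambda$. In the chain rule for $\partial_s^jc_{t-\tau}$, the derivative $D^i\phi_{-\tau}$ is applied to $i$ derivatives of $c_t$. Each term is thus $O(e^{-iat/4}e^{-j\delta'T})$ with $i\geq1$. The jet $J_{t-\tau}$ is a polynomial of degree at most $k$ in the entries of $J_t$, with coefficients $D^i\phi_{-\tau}(c_t(s))$, $i\leq k$. The $j$-th derivatives of these coefficients are $O(e^{k\Lambda\tau}e^{-j\delta'T})$ for the same reason. Hence (\ref{long}) holds at time $t-\tau$, with $\delta'$ and a larger $A$. A number of such steps bounded in terms of $\epsilon$ leads from $t_0$ to $\epsilon T$.

\smallskip\noindent\emph{Step 2.} Fix $\lambda\in(0,1)$. Let $z,z'$ be $T$-good, with $d(z,z')\leq Ce^{-\lambda T}$. Take $t=\epsilon T$ with $\epsilon<\lambda/\Lambda$, so that the jets $J_t$ and $J_t'$ of these two points can be read in the same chart. By (\ref{long}), on $[0,1]$ each of them is within $Ce^{-T}$ of a polynomial in $s$ of bounded degree. On $[0,s_0]$ we have directly
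\[
|J_t|\leq Ce^{k\Lambda t},\qquad |J_t-J'_t|\leq Ce^{(k+1)\Lambda t}e^{-\lambda T}.
\]
All norms on polynomials of bounded degree are equivalent, so these bounds hold on $[0,1]$. Compose with $\phi_{-t}$, viewing $T^1M$ as a submanifold of a Euclidean space. The $k$-jets of $\Theta$ at $z$ and $z'$ then differ by at most $Ce^{(L\epsilon-\lambda)T}$, where $L$ depends only on $k$ and $\Lambda$. For $\epsilon$ small this is at most $Ce^{-\lambda T/2}$.

\smallskip\noindent\emph{Step 3.} By (H1), every $v$ is within $Ce^{-aT}$ of a point of $\phi_{-T}\cK$ on its strong unstable leaf. Since $F^s$ is H\"older, there is $\lambda\in(0,1)$ such that each $z$ in a compact subset of the interior of $\Sigma$ is within $Ce^{-\lambda T}$ of a point $z_T\in\Sigma$ lying over $\phi_{-T}\cK$. Both $z_T$ and $z_{T+1}$ are $T$-good. By Step 2, the jets of $\Theta$ at $z_T$ converge uniformly as the integer $T$ tends to infinity, and the limit is continuous in $z$. If $\Theta$ is defined at $z$, the limit is its jet at $z$.
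\end{proof}

\begin{Lem}\label{complete}
The map $\Theta$ is defined on all of $F^s$ and on all of $F^u$.
\end{Lem}

\begin{proof}
By symmetry we consider $F^s$. Let $\bar\Theta:F^s\to T^1M$ be the extension given by Lemma~\ref{jets}. It suffices to show that $\bar\Theta$ takes its values in $O$. Indeed, an affine geodesic tangent to $F^s$ then stays for bounded times in a compact subset of $O$, with bounded speed, so it is complete.

Fix $(v_0,\theta_0)\in F^s$. The bundle $F^s=F\cap E^s$ is smooth along strong stable leaves, with continuous derivatives. Choose a local section $\theta$ with this regularity, such that $\theta(v_0)=\theta_0$ and $\theta$ is parallel at $v_0$ in the directions of $F^s(v_0)$. Put $e(v)=\bar\Theta(v,\theta(v))$.

Consider first $v$ in the weak stable leaf of a periodic point of $O$; such $v$ are dense. Let $Y$ be the constant combination of the $Y_i$ with $Y(v)=\theta(v)$. The map $\Theta(\cdot,Y(\cdot))$ is defined near $v$, and it is the time-one map of the continuation of $Y$. It preserves $F$, $X$ and $\omega$, hence the volume. By Lemma~\ref{jets}, its jets at $v$ extend continuously to all $v$ near $v_0$. In particular its differential extends to a continuous family of invertible maps $L_v$. For $w\in E^s(v)$ we have
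\[
De(w)=L_v\big(w+D_w(\theta-Y)\big),\qquad D_w(\theta-Y)\in F(v).
\]
By continuity, $e$ is $C^1$ along all the strong stable leaves and satisfies this formula. If $De(w)=0$ at $v_0$, then $w\in F\cap E^s=F^s$, so $D_w(\theta-Y)=0$ and $w=0$. Thus, near $v_0$, the map $e$ is injective on each strong stable plaque. Its lift to $T^1\tilde M$ preserves every strong stable leaf, so it also separates the plaques. By invariance of domain, $e$ is open near $v_0$.

For the dense set of $v$ considered above, the germ of $F$ at $e(v)$ is the image of its germ at $v$ by a volume preserving map with bounded jets. So each derivative of $F$ is bounded on a dense subset of a neighbourhood of $e(v_0)$. By Lemma~\ref{bounded} and the maximality of $O$, we get $e(v_0)\in O$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{null}]
Assume that $F^s\neq0$ and $F^u\neq0$. By (H1), the points whose forward orbit returns to $\cK$ at arbitrarily large times form a residual subset of each strong unstable leaf. The exponential of a small section of $F^u$ is a local diffeomorphism of such a leaf. We can therefore find two such points $v\neq w$ in one plaque of $F^u$. Then $W^{ss}(w)\subset O$. Moreover, the $F^s$-leaf of $v$ is unbounded in $W^{ss}(v)$, since it contains preimages, under arbitrarily large times, of plaques of a fixed size.

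Lift to $T^1\tilde M$ and write the geodesics of $v$ and $w$ as $(\eta_0,\xi_0)$ and $(\eta_0,\xi_1)$, with $\xi_0\ne\xi_1$. Let $\mathcal L$ be the universal cover of their $F$-leaf, and let $\cF^s$ and $\cF^u$ be the foliations of $\mathcal L$ tangent to $F^s$ and $F^u$. By Lemma~\ref{complete}, the developing map of $\mathcal L$ sends each of their leaves bijectively onto an affine subspace.

Let $v_r$, $0\leq r\leq1$, be any path in $\cF^s(v)$ starting at $v$, with backward endpoints $\eta_r$. If $\cF^u(v_r)$ meets $\cF^s(w)$, it does so transversally and at a single point $w_r$. The set of such $r$ is open and contains $0$, and $w_r$ is continuous on it. The points $v,v_r,w_r,w$ form a closed quadrilateral whose sides lie alternately in strong stable and strong unstable leaves. Comparing the Busemann functions at its vertices gives
\[
(\eta_r|\xi_1)-(\eta_r|\xi_0)=(\eta_0|\xi_1)-(\eta_0|\xi_0).
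\]
By (H4), $\eta_r$ lies in a compact subset $Q$ of $\partial\tilde M\setminus\{\xi_0,\xi_1\}$ which does not depend on the path.

Suppose that $w_r$ exists for $r<r_1$. It is the point of $W^{ss}(w)$ with backward endpoint $\eta_r$, so it converges as $r\to r_1$ to a point of $W^{ss}(w)\subset O$. The path $w_r$ is then eventually contained in one plaque of $F$, and converges in $\mathcal L$. Write $w_r=\Theta(v_r,\theta_r)$ with $\theta_r\in F^u(v_r)$. The developing map shows that $\theta_r$ converges. By Lemma~\ref{complete}, the limit of $w_r$ lies in $\cF^u(v_{r_1})$. Hence $w_r$ exists for all $r$.

So all the backward endpoints of $\cF^s(v)$ lie in $Q$. This means that $\cF^s(v)$ is bounded in $W^{ss}(v)$, a contradiction.
\end{proof}

\section{The algebraic hull of the geodesic flow}\label{hull}

Throughout this section, $M$ is \emph{not locally symmetric}.

\subsection{The hull and its Lie algebra}
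Let $V=\R^{2n}$ with its standard symplectic form. Let $G_k$ be the group of $k$-jets at $0$ of symplectic diffeomorphisms fixing $0$. It is a connected real algebraic group. The $k$-jets of symplectic charts $(V,0)\to\cG$ form a principal $G_k$-bundle $\mathcal P_k$ over $\cG$. A \emph{structure} of order $k$ is a smooth $\Gamma$-invariant section, over a dense open invariant set, of a bundle associated to $\mathcal P_k$ by an algebraic action of $G_k$. By Proposition~\ref{tensor}, structures which are tensors extend smoothly to $\cG$. So do connections, since an affine bundle embeds equivariantly in a vector bundle.

The action of $\Gamma$ on $\cG$ is topologically transitive. We recall the smooth form of Zimmer's reduction lemma \cite[Chapter 6]{Fe}. For such an action on a principal bundle with algebraic group $L$, a smooth invariant section of an associated algebraic bundle takes its values in a single $L$-orbit over a dense open set. It therefore reduces the bundle to a stabilizer. By the descending chain condition, $\mathcal P_k$ has a minimal smooth invariant reduction $Q_k$, over a dense open set, to a real algebraic subgroup $L_k$. This is the \emph{algebraic hull}. By minimality, \emph{each structure of order $k$ has the same value in all the frames of $Q_k$}.

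We choose $Q_{k+1}$ above $Q_k$. The image of $L_{k+1}$ in $L_k$ is Zariski dense, again by minimality, so it has finite index. Our goal is the following.

\begin{Thm}\label{full}
For every $k$, we have $L_k=G_k$.
\end{Thm}

Call $v\in\cG$ \emph{generic} if all the $Q_k$ are defined at $v$ and at $\sigma v$. For such $v$, let $\fg(v)$ be the Lie algebra of formal symplectic vector fields at $v$ which preserve all the $Q_k$. The images of the fibres $Q_j(v)$ in $Q_k(v)$ are nonempty unions of its finitely many components, so they stabilize as $j\to\infty$. Hence there are formal charts at $v$ all of whose jets lie in the $Q_k$. The $r$-jet of $Q_k$ is a structure of order $k+r$, so it is the same in all these charts. They all identify $\fg(v)$ with one Lie algebra $\fg$ of formal vector fields on $V$. Let $\fh\subset\fg$ consist of the fields which vanish at $0$.

\begin{Lem}\label{algebra}
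\begin{enumerate}
\item The algebra $\fg$ is transitive, and the $k$-jets of $\fh$ form the Lie algebra of $L_k$. The algebra $\fg(v)$ preserves the Taylor series of each structure defined at $v$.
\item The algebra $\fh$ fixes no nonzero vector of $V_\C$, and no nonzero linear form on an invariant subspace of $V_\C$.
\item A subspace, a tensor, a finite set of complex tensors, or a connection at $0$, which is canonically attached to $(\fg,\omega)$, defines a structure. If the construction does not depend on the sign of $\omega$, this structure is invariant under the flip.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Tangent vectors to $\mathcal P_k$ are $k$-jets of symplectic vector fields. The $r$-jet of $Q_k$ is constant on $Q_{k+r}$, so a field whose $(k+r)$-jet is tangent to $Q_{k+r}$ preserves $Q_k$ to order $r$. Hence $\fg$ is the inverse limit of the tangent spaces to the $Q_k$. The maps between them are onto, which proves the first sentence. The second holds because structures are constant on the $Q_k$.

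(2) The group $L_1$ contains the linear return map of a periodic orbit. A power of this map lies in the identity component and has no eigenvalue of modulus one.

(3) The inverse limit of the $L_k$ normalizes $\fg$, so it fixes the object. Its image in $L_k$ equals that of $L_j$ for $j$ large, which is Zariski dense. Thus $L_k$ fixes the object, and $Q_k$ turns it into a structure. Finally, the images of the $Q_k$ under the flip are structures. By (1), $\fg(\sigma v)\subset\sigma_*\fg(v)$, and by symmetry equality holds.
\end{proof}

We will use some elementary facts on transitive algebras, see \cite{GS}. An invariant formal tensor which vanishes at $0$ is zero, and a nonzero invariant ideal of formal functions is the unit ideal. Applying this to Fitting ideals, an invariant module of formal sections of a tensor or jet bundle is a subbundle. The Taylor series of a structure at a generic point is the unique invariant formal object with the given value. Differential identities for structures, such as integrability, can therefore be checked formally.

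\subsection{Splittings of the symplectic form}

\begin{Lem}\label{split}
Let $\{P_1,\dots,P_r\}$, $r\geq1$, be a structure consisting of nonzero projections of $T_\C\cG$, self-adjoint for $\omega$, with $P_iP_j=0$ for $i\neq j$. Assume that this set is invariant under complex conjugation and under the flip, and that the locally defined forms $\omega(P_i\cdot,\cdot)$ are closed. Then $r=1$ and $P_1=\mathrm{Id}$.
\end{Lem}

\begin{proof}
The tensors $\sum_iP_i^{\otimes j}$, $j\leq r$, extend smoothly to $\cG$. So the $P_i$ are locally bounded. Their limits are again nonzero projections with zero products, hence are distinct. It follows that the $P_i$ extend smoothly, and they are single valued because $\cG$ is simply connected. Passing to a finite cover of $M$, we may assume that each is $\Gamma$-invariant. It then preserves $E^s_\C$ and $E^u_\C$, and has the same rank on both by duality.

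Let $n=2$ and $P_1\neq\mathrm{Id}$. If $P_1$ is real, it defines a line field on $S^2$, which is impossible. Otherwise $i(P_1-\bar P_1)$ is an invariant complex structure on the plane $E^s$. By Theorem~\ref{quoted}(2), $M$ has constant curvature, which we have excluded.

Let $n\geq3$. Let $P$ be the sum of the flip orbit of $P_1$, let $2k>0$ be its rank, and put $\omega_1=\omega(P\cdot,\cdot)$. We have $\sigma^*\omega_1=-\omega_1$, whereas $\sigma$ acts trivially on $H^2(T^1M;\C)=H^2(M;\C)$. So $\omega_1=d\alpha_1$, and $\omega_2=\omega-\omega_1=d\alpha_2$ with $\alpha_2=\alpha-\alpha_1$. If $k<n$, Stokes' formula gives
\[
\int\alpha_1\wedge\omega_1^k\wedge\omega_2^{n-k}=\int\alpha_2\wedge\omega_1^{k+1}\wedge\omega_2^{n-k-1}=0,
\]
and similarly $\int\alpha_2\wedge\omega_1^k\wedge\omega_2^{n-k}=0$. Since $\omega^n=\binom nk\omega_1^k\wedge\omega_2^{n-k}$, the Liouville volume would vanish. Hence $P=\mathrm{Id}$.

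It remains to exclude the case where $r=2$ and the flip exchanges $P_1$ and $P_2$. Both then have rank $n/2$ on $E^s_\C$, so $n$ is even. They are not real, since $TS^n$ has nonzero Euler class and thus no proper subbundle. So $J=i(P_1-P_2)$ is a complex structure, self-adjoint for $\omega$, with $\sigma_*J=-J$. Identify $E^s(v)$ and $E^u(v)$ with $v^\perp$. Then $J|_{E^u(v)}$ is the transpose of $J|_{E^s(v)}$ for a definite form, so $-J|_{E^u(v)}$ and $J|_{E^s(v)}$ define the same orientation. But $-J|_{E^u(v)}=J|_{E^s(-v)}$. Thus $J|_{E^s}$ gives the vector space $v^\perp$ the same orientation at $v$ and at $-v$. No continuous orientation of $TS^n$ does so.
\end{proof}

\subsection{The finite dimensional case}

\begin{Pro}\label{infinite}
The algebra $\fg$ is infinite dimensional.
\end{Pro}

\begin{proof}
Assume that $\dim\fg<\infty$.

\smallskip\noindent{\bf The case where $\fg$ is not semisimple.}
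Let $\fa$ be the last nonzero term in the derived series of the radical. It is a canonical abelian ideal. For $Y,Y'\in\fa$, the function $\omega(Y,Y')$ is constant. The kernel of this form on $\fa$ is an ideal of $\fg$. It spans an invariant isotropic distribution, whose orthogonal is defined by the closed forms $\omega(Y,\cdot)$. By Lemma~\ref{algebra}(3) and Proposition~\ref{null}, this kernel is zero.

So the Hamiltonians $x_i,y_i$ of a symplectic basis of $\fa$ satisfy the canonical commutation relations. Hence $\fa$ spans a symplectic distribution, and the associated form $\pm\sum dx_i\wedge dy_i$ is closed. By Lemma~\ref{split}, $\fa$ is transitive. The connection for which $\fa$ is parallel is canonical, flat and torsion free, and it makes $\omega$ parallel. It defines a structure, which extends to $\cG$.

We obtain a symplectic developing map $\mathrm{dev}:\cG\to V$, equivariant for an affine action of $\Gamma$. Let $\lambda_0$ be a linear primitive of the symplectic form of $V$, and write $\alpha=dz+\mathrm{dev}^*\lambda_0$ on $T^1\tilde M$. The map $(\mathrm{dev},z)$ is equivariant for an action of $\Gamma$ on $V\times\R$ which preserves $dz+\lambda_0$. So $\alpha\wedge\omega^n$ is the pullback of a closed form on $(\tilde M\times V\times\R)/\Gamma$. This space is homotopy equivalent to $M$, whose dimension is less than $2n+1$. The Liouville volume form is then exact, a contradiction.

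\smallskip\noindent{\bf The case where $\fg$ is semisimple.}
The algebra $\fg$ lifts uniquely to an algebra of formal Hamiltonians. Through the Killing form, their values at $0$ define an element $\mu\in\fg$. Its centralizer is $\fh$, and our formal manifold is the germ of the adjoint orbit $G\mu$ with its usual symplectic form \cite{GS}. Here $G$ is the adjoint group.

The nilpotent part of $\mu$ commutes with $\fh$. By the Jacobson--Morozov theorem it lies in $[\mu,\fg]$, which is isomorphic to $V$ as an $\fh$-module. By Lemma~\ref{algebra}(2), it is zero. So $\mathrm{ad}\,\mu$ induces an invertible semisimple endomorphism $P$ of $V$. This is a structure, and it extends to $\cG$. Split $T\cG=V_-\oplus V_0\oplus V_+$ according to the signs of the real parts of its eigenvalues.

Suppose that $V_-\neq0$. The eigenspaces of $\mathrm{ad}\,\mu$ with nonpositive real part span a subalgebra, so $V_-^\perp=V_-\oplus V_0$ is integrable. Thus $V_-$ is null. By Proposition~\ref{null}, it lies in $E^s$ or in $E^u$; say in $E^s$. If $V_0=0$, then $E^s=V_-$ is smooth, and so is its flip $E^u$. This contradicts Theorem~\ref{quoted}(1). If $V_0\neq0$, the foliation tangent to $V_-^\perp\supset E^s$ is saturated by the fibres of the forward endpoint map $\cG\to\partial\tilde M$. It descends to a $\Gamma$-invariant $C^0$ foliation of $\partial\tilde M$ of positive dimension and codimension. This contradicts Theorem~\ref{quoted}(3).

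So $\mu$ is elliptic, and $J=P(-P^2)^{-1/2}$ is an invariant complex structure preserving $\omega$. It preserves $E^s$ and $E^u$, so $n=2m$. The canonical connection of the reductive homogeneous space $G\mu$ also defines a structure, which extends to $\cG$. Its torsion and its curvature, as well as $\omega$ and $J$, are parallel. Since $\cG$ is simply connected and the model is complete, there is an affine local diffeomorphism $\cG\to G\mu$ preserving $\omega$ and $J$, see \cite[Chapters VI and X]{KN}.

Let $K\subset G$ be a maximal compact subgroup whose Lie algebra contains $\mu$. The orbit $G\mu$ retracts onto the compact symplectic submanifold $K\mu$ \cite{Mos}. The dimension of $K\mu$ is the negative index of the Killing metric $\pm\omega(P^{-1}\cdot,\cdot)$. This metric is invariant under the flow, so $E^s$ is isotropic for it and the index is $n$. Hence $H^n(G\mu;\R)$ is spanned by $[\omega]^m$. It follows that the Chern class $c_m(T\cG,J)$ vanishes on the Lagrangian sphere $T_x^1\tilde M$. On the other hand, $E^u$ is the conjugate dual of $E^s$, so these complex bundles are isomorphic. On the sphere, $c_m(T\cG,J)=2c_m(E^s)$ is, up to sign, twice the Euler class of $S^{2m}$. This is a contradiction.
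\end{proof}

\subsection{The characteristic variety}
Let $\hat\fg\subset\C[[V]]$ consist of the Hamiltonians of $\fg_\C$, constants included. Their terms of lowest degree span a graded space of polynomials $S=\bigoplus S_k$. It is closed under the Poisson bracket and contains the linear functions, so it is closed under differentiation. Its annihilator is therefore a homogeneous ideal $\mathcal I$ of operators with constant coefficients. The zero set of $\mathcal I$ is the \emph{characteristic variety}
\[
\Xi=\{\zeta\in V_\C^*\ :\ \zeta^k\in S_k\text{ for all }k\}.
\]
By Proposition~\ref{infinite} and the Nullstellensatz, $\Xi\neq\{0\}$. Let $A$ be its linear span, and let $D\subset V_\C$ be the annihilator of $A$. Both are real and canonical, so they define structures. We also write $\omega$ for the dual form on $V_\C^*$.

\begin{Lem}\label{components}
Each irreducible component of $\Xi$ is either orthogonal to $A$, or is a linear subspace which is not isotropic and is orthogonal to all the other components.
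\end{Lem}

\begin{proof}
Let $\zeta,\eta\in\Xi$ with $\omega(\zeta,\eta)\neq0$. The bracket $\{\zeta^{i+1},\eta^{j+1}\}$ is a nonzero multiple of $\zeta^i\eta^j$, so $\zeta+\eta\in\Xi$. Now let $\Xi_1,\Xi_2$ be components, possibly equal, which are not orthogonal. By density, $\Xi_1+\Xi_2\subset\Xi$. This set is irreducible and contains both components. So $\Xi_1=\Xi_2=\Xi_1+\Xi_1$.
\end{proof}

\begin{Lem}\label{integrable}
The distribution $D$ is integrable.
\end{Lem}

\begin{proof}
Let $\mathcal D$ be the ring of differential operators with coefficients in $\C[[V]]$, and let $\mathcal J$ be the left ideal which kills $\hat\fg$. It is invariant under $\fg$, so each graded piece $(\gr\mathcal J)_k$ is an invariant subbundle. Its fibre at $0$ is contained in $\mathcal I_k$. Conversely, an element of $\mathcal I_k$ extends to a linear form on $k$-jets at $0$ which kills $\hat\fg$. The $k$-jets of $\hat\fg$ span an invariant subbundle of the jet bundle, so this form is the value at $0$ of an operator of order $k$ in $\mathcal J$. The fibre is thus $\mathcal I_k$.

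For $N$ large, $\mathrm{Sym}^ND\subset\mathcal I_N$. By invariance, this inclusion of fibres is an inclusion of formal subbundles. So the sections of $D$ lie in the radical of $\gr\mathcal J$. By Theorem~\ref{quoted}(4), so do their Lie brackets. The values of these brackets at $0$ vanish on $\Xi$, that is, they lie in $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{full}]
Let $A_0$ be the kernel of $\omega|_A$, and let $\Xi_1,\dots,\Xi_r$ be the components not contained in $A_0$. They are linear, and $A=A_0+\sum\Xi_i$. For $\zeta\in\Xi$, the Hamiltonian $\zeta^2$ is the linear part of an element of $\fh_\C$. It acts on $A$ by $\eta\mapsto2\omega(\zeta,\eta)\zeta$, and it acts trivially on $D$.

We first show that $A_0=0$. Let $x_1,\dots,x_m$ be local first integrals of $D$ whose differentials form a frame of $A$. The formula
\[
\tau_w(dx_i,dx_j)=w\cdot\{x_i,x_j\},\qquad w\in D,
\]
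defines an invariant tensor. Each form $\tau_w$ is killed by all the $\zeta^2$, which means that
\[
\omega(\zeta,\cdot)\wedge\tau_w(\zeta,\cdot)=0\quad\text{on }A,\qquad\zeta\in\Xi .
\]
On $\Xi_i$, the linear maps $\zeta\mapsto\omega(\zeta,\cdot)$ and $\zeta\mapsto\tau_w(\zeta,\cdot)$ are thus pointwise dependent, and the first has rank at least two. So the second is $\lambda_i(w)$ times the first. The linear form $\lambda_i$ on $D$ is fixed by $\fh$, so it is zero by Lemma~\ref{algebra}(2). Moreover $\tau_w$ vanishes on $A_0\times A_0$, because the matrix $\{x_i,x_j\}$ has constant rank. Hence $\tau=0$.

The local leaf space of $D$ is therefore a Poisson manifold of constant rank. The differentials of its Casimir functions span $A_0$. So the symplectic dual of $A_0$ is a null distribution, and it is invariant under the flip. By Proposition~\ref{null}, $A_0=0$.

Now the duals $V_1,\dots,V_r$ of the $\Xi_i$ are mutually orthogonal symplectic subspaces, with $r\geq1$. Let $V'$ be the orthogonal of their sum, $P_i$ the orthogonal projection onto $V_i$, and $\omega_i=\omega(P_i\cdot,\cdot)$. The $3$-form $d\omega_i$ is fixed by $\fh_\C$, whose linear part contains each $\mathfrak{sp}(V_j)$. So it is a sum of terms $\omega_j\wedge\ell_j$, with $\ell_j\in V'^*$, and of a $3$-form on $V'$. The $\ell_j$ vanish by Lemma~\ref{algebra}(2). The last term vanishes because $V'\subset\ker\omega_i$. Thus the $\omega_i$ are closed.

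By Lemma~\ref{split}, $\Xi=V^*_\C$. Then $S$ contains all polynomials, so $L_k$ and $G_k$ have the same Lie algebra. As $G_k$ is connected, they are equal.
\end{proof}

\subsection{Differential equations for horospheres}

\begin{proof}[Proof of Theorem~\ref{free}]
Let $\Lambda$ be the space of $k$-jets of Lagrangian submanifolds through $0\in V$. It is homogeneous under $G_k$. The normal geodesics of a hypersurface form a Lagrangian submanifold of $\cG$. This identifies $J^{k+1}$ with an open subset of the bundle over $T^1M$ with fibre $\Lambda$, and $j^{k+1}$ with the section $\ell$ given by the stable leaves. We must show that $\ell$ is free.

Consider the smooth submanifolds $Z$ of this bundle which submerse to $T^1M$ and contain the graph of $\ell$ over some open set. Keep those of least dimension. The corresponding open sets cover an invariant, hence dense, open set $O$. By Lemma~\ref{holder}(1), $\ell$ is free as a section of $Z$. We are done if $Z$ has codimension zero, so assume that it does not. By freeness, the equations of one such $Z$ are flat on any other along the graph. Hence the \emph{formal} germ $Z_v$ of the fibre of $Z$ at $\ell(v)$ does not depend on $Z$, and it is equivariant under the flow.

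Embed $\Lambda$ equivariantly in a projective space. Let $R_d$ be the $G_k$-module of forms of degree $d$, modulo those vanishing on $\Lambda$. Let $N(v)$ be the subspace of the corresponding fibre consisting of the forms which vanish on $Z_v$. We claim that, for a suitable $d$, we have $N(v)\neq0$ at all the periodic points of $O$.

Let $v$ have period $T$. The jets transverse to $E^u(v)$ form an affine space $\mathbb A\subset\Lambda$ with origin $\ell(v)$. The stabilizer $G'\subset G_k$ of the pair $(\ell(v),E^u(v))$ acts algebraically on $\mathbb A$, and contains the jet $\gamma$ of the return map. All such pairs are conjugate, so $\mathbb A$ and $G'$ may be regarded as independent of $v$. The tangent space $T_0\mathbb A$ consists of the $(k+1)$-jets of functions on $W^{ss}(v)$ with zero $1$-jet. On it, the eigenvalues of $\gamma$ have moduli in $[e^{2aT},e^{(k+1)bT}]$.

Let $\mathfrak m$ be the maximal ideal of $\R[[\mathbb A]]$, and fix $q>(k+1)b/2a$. Let $\mathcal E\subset\R[[\mathbb A]]$ be the sum of the generalized eigenspaces of $\gamma$ with eigenvalues of modulus at most $e^{(k+1)bT}$. It maps isomorphically onto the analogous subspace of $\R[[\mathbb A]]/\mathfrak m^q$. Choose once and for all a finite dimensional $G'$-module $\mathcal W$ of polynomials which maps onto $\R[[\mathbb A]]/\mathfrak m^q$. Then $\mathcal E\subset\mathcal W$. The ideal of $Z_v$ is closed and $\gamma$-invariant, so it is preserved by the spectral projection onto $\mathcal E$. This projection does not change linear terms, and the ideal contains an element with nonzero linear term. So a nonzero element of $\mathcal W$ vanishes on $Z_v$. Clearing denominators proves the claim.

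The subspace $N(v)$ is defined by linear conditions which depend continuously on $v$. Its dimension is thus minimal on a dense open invariant set, and it is positive there by the claim. We show that $N$ is smooth on this set. Take coordinates $(v,y)$ on $Z$, in which $\ell$ is a free map $u$. A basis of $R_d$ restricts to smooth functions $f_i(v,y)$, and $N(v)$ is defined by
\[
\textstyle\sum_ic_i\,\partial_y^\kappa f_i(v,u(v))=0\quad\text{for all }\kappa .
\]
Select a maximal independent set of these conditions, and solve them at all nearby points $(v,y)$, giving constant values to the free unknowns. This yields smooth vectors $c(v,y)$ which span $N(v)$ for $y=u(v)$. Differentiate the selected conditions in $y$. On the graph, $c$ satisfies all the conditions, so $\partial_yc$ satisfies the selected ones, with zero free unknowns. Hence $\partial_yc=0$ on the graph. By Lemma~\ref{holder}(2), $c(v,u(v))$ is smooth in $v$.

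So $N$ is a structure. By Theorem~\ref{full}, it corresponds to a nonzero $G_k$-invariant subspace of $R_d$. The elements of this subspace all vanish at one point of $\Lambda$, hence on $\Lambda$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{examples}]
By (H1), a condition of type (1) or (2) passes from one horosphere to all. In (2) we may take the polynomial to be symmetric. By the Gauss equation, the scalar curvature of a hypersurface is $(\operatorname{tr}U)^2-\operatorname{tr}U^2$ plus a smooth function of its normal. In each case we thus get a smooth function on $J^2$ which vanishes on $j^2$ over an open set and is a nonzero polynomial on each fibre. Such a function is nowhere flat.
\end{proof}

\section{From an isometry of horospheres to an isometry of the covers}\label{isometry}

We now prove Theorem~\ref{main}. Until Subsection~\ref{end}, we assume that $M$ is not locally symmetric. By Corollary~\ref{examples}, $H$ has nonconstant scalar curvature. So does $H'$, hence $M'$ is not locally symmetric either, and the two manifolds play the same role.

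\subsection{Curvature coordinates}
On a Riemannian $n$-manifold, put
\[
I=(\Scal,\Delta\Scal,\dots,\Delta^{n-1}\Scal).
\]

\begin{Lem}\label{coordinates}
The set $W$ of vectors $v$ such that $I$ is a system of local coordinates on $H_v$ at the foot point of $v$ is open and dense.
\end{Lem}

\begin{proof}
Write a hypersurface normal to $v$ as the graph of a function $u$ in normal coordinates. At the origin, $d\Delta^j\Scal$ is a polynomial in the $(2j+3)$-jet of $u$. By the Gauss equation, its $i$-th component is affine in the derivatives of order $2j+3$, with symbol
\[
\pm2\zeta_i|\zeta|^{2j}\big((\operatorname{tr}U)|\zeta|^2-U(\zeta,\zeta)\big).
\]
If $U>0$, these $n$ polynomials are independent. We can then prescribe the covectors $d\Delta^j\Scal$ one after the other. So $(\det dI)^2$ is a nonzero polynomial on every fibre of $J^{2n+1}$. By Theorem~\ref{free}, it does not vanish on $j^{2n+1}$ over any open set.
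\end{proof}

\subsection{The space of isometries between horospheres}
Let $\tilde{\mathcal R}$ be the set of triples $(v,v',f)$, where $v\in T^1\tilde M$, $v'\in T^1\tilde M'$, and $f:H_v\to H_{v'}$ is an isometry matching the foot points. Through $df$, it is a subset of the bundle of linear isometries $v^\perp\to v'^\perp$, and it is closed by (H2). The quotient $\mathcal R=\tilde{\mathcal R}/(\Gamma\times\Gamma')$ is compact and, by hypothesis, nonempty. We use an invariant Riemannian distance on this bundle, for which both projections are $1$-Lipschitz.

\begin{Lem}\label{drift}
\begin{enumerate}
\item There is $\epsilon_0>0$ such that two triples at distance at most $\epsilon_0$, with the same $v$ and the same target horosphere, are equal.
\item For each $\epsilon\in(0,\epsilon_0)$ there is $\delta(\epsilon)\in(0,\epsilon)$ with the following property. Let $\rho_s=(v_s,v'_s,f)$ and $\bar\rho_s=(w_s,w'_s,\bar f)$ be paths in $\tilde{\mathcal R}$ along which $f$ and $\bar f$ are fixed. If $d(\rho_0,\bar\rho_0)$, $d(v_s,w_s)$ and $d(v'_s,W^{ss}(w'_0))$ are at most $\delta(\epsilon)$ for all $s$, then $d(\rho_s,\bar\rho_s)<\epsilon$ for all $s$.
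\end{enumerate}
\end{Lem}

\begin{proof}
(1) By (H1) and Lemma~\ref{coordinates}, a ball of fixed radius $D$ in $H_v$ contains a ball of fixed small radius on which $I$ is injective. The isometry $\bar f^{-1}f$ of $H_v$ preserves $I$, and it is close to the identity on the ball of radius $D$ around the foot point. So it is the identity on an open set, hence everywhere.

(2) Otherwise, let $\delta\to0$, stop at the first $s$ with $d(\rho_s,\bar\rho_s)=\epsilon$, and pass to a limit modulo $\Gamma\times\Gamma'$. In $T^1\tilde M'$, lying on the same strong stable leaf is a closed relation. The two limit triples therefore contradict (1).
\end{proof}

\begin{Lem}\label{concentric}
Let $(v,v',f)$ and $(\phi_tv,w',\bar f)$ be sufficiently close. Then $v'$ and $w'$ have the same forward endpoint. If $t=0$, the two triples are equal.
\end{Lem}

\begin{proof}
Put $\epsilon_1=\delta(\epsilon_0/2)$. Suppose first that $t=0$, that the triples are $\epsilon_1$-close, and that $w'\in W^{ss}(\phi_{t'}v')$ for some $t'$. Then $|t'|\leq\epsilon_1$, and Lemma~\ref{drift}(2) applies along every path of $H_v$. So the isometry $\bar ff^{-1}:H_{v'}\to H_{w'}$ is at bounded distance from the projection along geodesics. If $t'\neq0$, this projection multiplies all distances by factors bounded away from $1$, by (H3). This is impossible, since $H_{v'}$ is unbounded. Hence $t'=0$, and the triples are equal by Lemma~\ref{drift}(1).

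It remains to prove the first assertion. Suppose that it fails for a sequence of pairs of triples whose distance tends to zero, so that $t\to0$. Let $\xi'\neq\eta'$ be the endpoints of $v'$ and $w'$, and put $\tau=\delta(\epsilon_1)/2$. The Busemann function $\beta$ of $\eta'$ which vanishes on $H_{w'}$ is unbounded on $H_{v'}$. Choose a path $v'_s$ in $W^{ss}(v')$, starting at $v'$ and ending at the first point where $|\beta|=\tau$. Along it, $B_{\xi'}+B_{\eta'}$ varies by at most $2\tau$. By (H4), the angle between $\xi'$ and $\eta'$ tends to zero uniformly along the path. Hence $d(v'_s,W^{ss}(w'))\leq\tau+o(1)$.

Let $v_s$ correspond to $v'_s$ under $f$, and put $w_s=\phi_tv_s$. By Lemma~\ref{drift}(2), the triples at the end of the path are $\epsilon_1$-close. In the limit, modulo $\Gamma\times\Gamma'$, we get two $\epsilon_1$-close triples with the same $v$, whose targets are concentric and at distance $\tau$. This contradicts the first paragraph.
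\end{proof}

\begin{Pro}\label{family}
There are a constant $c\neq0$, a map $\xi\mapsto\xi'$ between the boundaries, and homeomorphisms $\psi_\xi:\tilde M\to\tilde M'$, $\xi\in\partial\tilde M$, with the following properties.
\begin{enumerate}
\item We have $B_{\xi'}\circ\psi_\xi=cB_\xi+\kappa(\xi)$ for some function $\kappa$, and $\psi_\xi$ is an isometry on each horosphere centred at $\xi$. One of these isometries is the given $f$.
\item For an isomorphism $\gamma\mapsto\gamma'$ between finite index subgroups $\Gamma_0\subset\Gamma$ and $\Gamma'_0\subset\Gamma'$, we have $\psi_{\gamma\xi}\circ\gamma=\gamma'\circ\psi_\xi$.
\item Each $\psi_\xi$ is smooth. Its jets at $x$ are continuous in $(x,\xi)$, and locally H\"older on $W$.
\end{enumerate}
\end{Pro}

\begin{proof}
By Lemma~\ref{concentric}, the projection $\mathcal R\to T^1M$ is locally injective. Its fibres are thus finite, and their cardinality is upper semicontinuous. The cardinality is constant along strong stable leaves, hence constant by (H1). So this projection is a finite covering, and so is $\mathcal R\to T^1M'$.

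Since $T^1\tilde M$ and $T^1\tilde M'$ are simply connected, the component of $\tilde{\mathcal R}$ containing $f$ projects homeomorphically onto both. This gives a homeomorphism $\psi:T^1\tilde M\to T^1\tilde M'$ which induces isometries between horospheres. The stabilizer of the component acts cocompactly on it, and it is the graph of an isomorphism as in (2).

By Lemma~\ref{concentric}, $\psi(\phi_tv)\in W^{ss}(\phi_{\tau(v,t)}\psi(v))$ for small $t$, with $\tau$ continuous. The function $\tau(\cdot,t)$ is $\Gamma_0$-invariant and constant on strong stable leaves, so it is constant. It is additive in $t$, hence $\tau=ct$, and $c\neq0$ because $\psi$ is injective. Thus $\psi(x,\xi)=(\psi_\xi(x),\xi')$, and (1) and (2) hold.

The homeomorphism $\xi\mapsto\xi'$ is equivariant. It is therefore the boundary map of a smooth equivariant quasi-isometry $F:\tilde M\to\tilde M'$, and it is H\"older. The function
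\[
(x,\xi)\mapsto B_{\xi'}(F(x))-B_{\xi'}(\psi_\xi(x))=B_{\xi'}(F(x))-cB_\xi(x)-\kappa(\xi)
\]
is continuous and $\Gamma_0$-invariant, and its derivative along the flow is H\"older. By Liv\v sic's theorem \cite{Li} it is H\"older, and so is $\kappa$.

Near a point of $W$, we have $\psi_\xi=(I',B_{\xi'})^{-1}\circ(I,cB_\xi+\kappa(\xi))$, where $I$ and $I'$ are computed on the horospheres centred at $\xi$ and $\xi'$. With (H2), this proves (3) on $W$. Any other point is joined to $W$ by a path in its horosphere. Along this path, an isometry is determined by its $1$-jet at the end, through the equations of geodesics and of parallel transport. These equations depend smoothly on the level of the horosphere and continuously on $\xi$, which completes (3).
\end{proof}

\subsection{Linearization}
The pairs $(B,\psi)=(B_\xi,\psi_\xi)$ satisfy a system of first order differential equations. By Theorem~\ref{free}, we can vary $B$ in this system as if it were an arbitrary solution of $|dB|=1$. Put $\nu=\nabla B$.

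\begin{Lem}\label{linearize}
Assume that, for all $(x,\xi)$ in a nonempty open set $W'\subset W$, the germs of $(B_\xi,\psi_\xi)$ at $x$ satisfy a fixed smooth system of equations in $x$, $dB$, $\psi$ and $d\psi$. Then at some point of $W'$ the following holds for all $k$. Each $k$-jet $\beta$ with zero $1$-jet which solves $\nu\beta=0$ to order $k-1$ is part of a $k$-jet $(\beta,\dot\psi)$ which solves the linearized system to order $k-1$.
\end{Lem}

\begin{proof}
Fix $k$, and normalize $B_\xi(x)=0$. By Lemma~\ref{holder}(1), near each point of a dense open set, the $k$-jet of $(B_\xi,\psi_\xi)$ at $x$ has the form $\varphi(v,u(v))$, with $v=(x,\xi)$, $\varphi$ smooth and $u$ free. The equations and their derivatives of order less than $k$, composed with $\varphi$, vanish on the graph of $u$. So their $u$-derivatives vanish there too. Thus the image of $\partial_u\varphi$ consists of solutions of the linearized system.

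The $k$-jets of solutions of $|dB|=1$ with a given $1$-jet form a fibre of $J^k$, and its tangent space consists of the jets $\beta$ in the statement. By Theorem~\ref{free} and Lemma~\ref{holder}(3), all of them are attained for $v$ in a dense open subset of $W'$. Baire's theorem gives a point which works for all $k$.
\end{proof}

The jets $\beta$ in this lemma form a space of dimension $\binom{n+k}{n}-n-1$. We compare this with a standard upper bound. Consider a linear system in scalar unknowns and a vector field $Z$, formed by first order equations in the scalars alone, and by equations of first order in $Z$ and of order zero in the scalars. Filter its solutions by the order of vanishing, counting terms of degree $j+1$ of $Z$ with terms of degree $j$ of the scalars. The leading term of a solution is a homogeneous solution of the principal part, frozen at $x$. The dimensions of these spaces of homogeneous solutions are the Hilbert function of a graded module. Its support is the \emph{characteristic cone}, the set of complex covectors at which the principal symbol has a kernel. If this cone has dimension at most $n-1$, the $k$-jets of solutions to order $k-1$ have scalar parts, truncated at order $k-1$, in a space of dimension $O(k^{n-1})$. Hence:
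\begin{equation}\label{cone}
\begin{minipage}{0.8\textwidth}
such a system, if it follows from the linearized system and has $\beta$ among its unknowns, has a characteristic cone of dimension at least $n$ at the point given by Lemma~\ref{linearize}.
\end{minipage}
\end{equation}

\begin{Pro}\label{isom}
Each $\psi_\xi$ is an isometry.
\end{Pro}

\begin{proof}
Let $G=\psi^*g'$, and let $h$ be the metric of the level sets of $B$. By Proposition~\ref{family},
\begin{equation}\label{system}
|dB|_g=1,\qquad |dB|_G=1/|c|,\qquad G=g\ \text{ on }\ker dB .
\end{equation}
Put $\nu'=c^2\nabla^GB$. Then $dB(\nu)=dB(\nu')=1$, so $Y=\nu-\nu'$ is tangent to the horospheres. On them, put $U=\frac12\mathcal L_\nu h$ and $U'=\frac12\mathcal L_{\nu'}h$. Both forms are definite by (H3), and $\mathcal L_Yh=2U-2U'$. We write $\odot$ for the symmetrized tensor product.

\smallskip\noindent{\bf The field $Y$ vanishes on $W$.}
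Otherwise, apply Lemma~\ref{linearize} to (\ref{system}) on an open set where $Y\neq0$. The variation of $G$ is $\mathcal L_ZG$, with $Z=d\psi^{-1}\dot\psi$. Write $Z=Z^T+z\nu'$, with $Z^T$ tangent to the horospheres, and put $\beta'=\beta-z$.

The first equation gives $\nu\beta=0$. The variation $(z,\mathcal L_ZG)$ of $(B,G)$ is a Lie derivative, so it satisfies the linearization of the second equation. Subtracting it gives $\nu'\beta'=0$. A vector $e\in\ker dB$ varies by $-d\beta(e)\nu$, and $(G-g)(\nu,e)=h(Y,e)$. So the third equation gives, on $\ker dB$,
\[
\mathcal L_{Z^T}h+2zU'=2\,d\beta\odot h(Y,\cdot)=\mathcal L_{\beta Y}h-2\beta(U-U').
\]
With $Z_1=\beta Y-Z^T$, we arrive at
\[
\nu\beta=0,\qquad(\nu-Y)\beta'=0,\qquad\mathcal L_{Z_1}h=2\beta U-2\beta'U' .
\]
Describe a complex covector by its value $\tau$ on $\nu$ and its restriction $\zeta$ to $\ker dB$. The kernel of the symbol consists of the triples $(\beta_0,\beta'_0,z_0)$ with
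\[
\tau\beta_0=0,\qquad(\tau-\zeta(Y))\beta_0'=0,\qquad\zeta\odot z_0=\beta_0U-\beta'_0U'.
\]
The covectors with $\zeta=0$ form a line. If $\zeta\neq0$, a nonzero triple has $(\beta_0,\beta_0')\neq0$. If both $\beta_0$ and $\beta_0'$ are nonzero, then $\tau=\zeta(Y)=0$. If only one is, then $\tau$ is determined by $\zeta$, and $U$ or $U'$ vanishes on $\ker\zeta$. This is a proper algebraic condition on $\zeta$, because it fails for real $\zeta$ when $n\geq2$. So the characteristic cone has dimension at most $n-1$, which contradicts (\ref{cone}).

\smallskip\noindent{\bf We have $c^2=1$.}
Since $Y=0$, the pairs $(B,\psi)$ satisfy on $W$ the system
\[
|dB|_g=1,\qquad G=g+(c^2-1)\,dB^2 .
\]
Its linearization is $\nu\beta=0$ and $\mathcal L_ZG=2(c^2-1)\,dB\odot d\beta$. Now $\mathcal L_{\beta\nu}G=2\beta\Hess B+2c^2dB\odot d\beta$. So $Z_2=Z-(1-c^{-2})\beta\nu$ satisfies
\[
\nu\beta=0,\qquad\mathcal L_{Z_2}G=-2(1-c^{-2})\,\beta\Hess B .
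\]
If $c^2\neq1$, a nonzero characteristic covector $(\tau,\zeta)$ has $\tau=0$, and $U$ vanishes on $\ker\zeta$. This again contradicts (\ref{cone}).

\smallskip
Thus $\psi_\xi^*g'=g$ at $x$ for all $(x,\xi)\in W$. By Lemma~\ref{coordinates} and Proposition~\ref{family}(3), this holds everywhere.
\end{proof}

\subsection{Conclusion}\label{end}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that one of the manifolds is not locally symmetric. By Propositions~\ref{family} and~\ref{isom}, $f$ extends to an isometry $\psi_\xi$. By cocompactness, all the $\psi_\xi$ are at bounded distance from one equivariant map. Isometries at bounded distance from each other coincide in negative curvature, so $\psi_\xi$ does not depend on $\xi$. By Proposition~\ref{family}(2), it descends to an isometry $\tilde M/\Gamma_0\to\tilde M'/\Gamma'_0$.

Suppose now that both manifolds are locally symmetric. Then $H$ and $H'$ are simply connected nilpotent Lie groups with left invariant metrics, and we choose their identity elements to correspond under $f$. An isometry between such groups which matches the identity elements is a group isomorphism \cite{Wi}. If the groups are abelian, both manifolds have constant curvature. Otherwise, split the Lie algebra of $H$ orthogonally as $\mathfrak v\oplus\mathfrak z$, where $\mathfrak z$ is the centre. In horospherical coordinates, the metric of $\tilde M$ is
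\[
dt^2+e^{-2\lambda t}h|_{\mathfrak v}+e^{-4\lambda t}h|_{\mathfrak z}
\]
for some $\lambda>0$. The dimensions of $\mathfrak v$ and $\mathfrak z$ determine $\tilde M$ up to scale. Under scaling, $\lambda$ and the norm of the Lie bracket are multiplied by the same factor. Since $f$ preserves the splitting and the norm of the bracket, we get $\lambda=\lambda'$. Then $(t,y)\mapsto(t,f(y))$ is the required isometry.
\end{proof}

\end{document}
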